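\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\tM}{\widetilde M}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\NORM}[1]{|\!|\!|#1|\!|\!|}

\title[The inviscid limit with partially analytic data]{The inviscid limit with data analytic only near the critical points of the wall pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

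\begin{document}

\begin{abstract}
We study the 2D Navier-Stokes equations with the no-slip condition in a bounded domain. The wall, and the initial velocity near it, are of Gevrey class $s<3/2$. They are required to be analytic only near the critical points of the initial pressure along the wall, which may be finite in number. We prove convergence to the Euler solution in the energy norm, at the sharp rate $\nu^{1/4}$, on a time interval independent of the viscosity. No symmetry, sign, or concavity condition is imposed.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\mathbb R^2$ be a smooth bounded domain. We are concerned with the behavior as $\nu\to0$ of the solution to the Navier-Stokes equations
\begin{equation}\label{NS}
\p_tu-\nu\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,\qquad u|_{t=0}=u_0,
\end{equation}
subject to the no-slip condition
\begin{equation}\label{noslip}
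u|_{\p\Omega}=0 .
\end{equation}
The datum $u_0$ is independent of $\nu$ and satisfies \eqref{noslip}. The expected limit is the solution $(\bar u,\bar p)$ of the Euler equations with the same datum, of which only the normal component vanishes on $\p\Omega$.

Kato~\cite{Kato} showed that $u\to\bar u$ in $L^\infty_tL^2_x$ if and only if the energy dissipated within distance $\mathcal O(\nu)$ of the wall tends to zero. For general smooth data it is not known whether this happens, even for a short time.

Sammartino and Caflisch~\cite{SC} proved the convergence for analytic data in a half space, and Maekawa~\cite{Mae} proved it for vorticity supported away from the wall; see also~\cite{WWZ,FTZ,NN}. Kukavica, Vicol, and Wang~\cite{KVW} in 2D, and Wang~\cite{Wang} in 3D, showed that analyticity in a strip along the wall is enough. Bounded planar domains with analytic boundary were treated by Wang and Wang~\cite{WW} and, for data analytic near the boundary, by Bardos, Nguyen, Nguyen, and Titi~\cite{BNNT}. Recent works allow singular vorticity in the interior~\cite{HWYZ,WYZ}. In all these results the wall and the data are analytic along the \emph{whole} boundary.

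Without analyticity, a boundary layer with an inflection point may be destroyed by the Rayleigh instability~\cite{Gre}. Concave layers have a weaker instability~\cite{GGN}, which corresponds to the Gevrey index $3/2$. G\'erard-Varet, Maekawa, and Masmoudi~\cite{GMM1,GMM2} proved that, in the half plane, a given boundary layer expansion which is concave along the whole wall is stable under Gevrey $3/2$ perturbations whose size is a power of $\nu$; see also~\cite{CWZ}. To our knowledge it has remained open whether analyticity may be dropped on any part of the wall without such a structural assumption. In particular, we know of no result for a non-analytic wall along which the Euler flow slips.

The purpose of this paper is to show that analyticity is needed only near the set $\Sigma$ of critical points of $\bar p(0)|_{\p\Omega}$. Elsewhere, Gevrey regularity of any index $s<3/2$ suffices, both for the datum and for the wall (Theorem~\ref{T2}). The set $\Sigma$ is never empty, but it may consist of finitely many points (Remark~\ref{example}). We do not treat the endpoint $s=3/2$, and the problem for general smooth data remains open.

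The reason behind the result is the following. Since $u_0$ vanishes on the wall, the slip velocity of the Euler flow is $-t\p_x\bar p(0)+\mathcal O(t^2)$, where $x$ is the tangential variable. Away from $\Sigma$ the pressure gradient is therefore favorable for a short time. We deduce, by a maximum principle, that the Navier-Stokes velocity itself has a concave profile there, up to a small error. The Prandtl equations are not used.

Two difficulties arise in exploiting this. First, the pressure couples the analytic region to the rest of the flow, while the cancellation due to concavity is nonlocal. We localize the pressure by maximal regularity for the Stokes system, and we express the cancellation through a local version of Arnold's energy--Casimir functional~\cite{Arn}. Second, this functional is incompatible with the vorticity created at the wall. We cut it off in a thin sublayer, and we recover the velocity in the sublayer from a Rellich identity and a one-dimensional parabolic inequality.

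Several ingredients come from earlier work. The use of high order norms on a shrinking neighborhood of the wall, joined to Sobolev estimates in the interior, is from~\cite{KVW,Wang}. An analytic region was combined with monotone or convex regions by Kukavica, Masmoudi, Vicol, and Wong~\cite{KMVW} for the Prandtl and hydrostatic Euler equations. From~\cite{GMM2} we take the truncation of the norms at $\mathcal O(\nu^{-1/2})$ derivatives, as well as the idea of a Rayleigh weight which is regularized, at the order $n$, in a sublayer of relative thickness about $n^{-1/2}$. The estimates on nested domains follow Morrey and Nirenberg~\cite{MN}.

\section{Preliminaries}

\subsection{Notation}
We write $\e=\sqrt\nu$, $\tau=t+\nu$, $\nabla^\perp=(-\p_y,\p_x)$, and $\curl v=\p_xv_2-\p_yv_1$. We assume $\nu,t\le1$. A function is of class $G^\sigma$ on a set if
\begin{equation}\label{gev}
|\p^\alpha F|\le C^{|\alpha|+1}|\alpha|!^\sigma
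\end{equation}
there for all $\alpha$, so that $G^1$ is the analytic class. The initial Euler pressure $p_0=\bar p(0)$ solves $-\Delta p_0=\dv(u_0\cdot\nabla u_0)$ with zero Neumann data, and we set
\[
\Sigma=\{\text{points of }\p\Omega\text{ at which the tangential derivative of }p_0\text{ vanishes}\}.
\]
Our standing assumption is the following.
\begin{itemize}
\item[(A)] The field $u_0\in C^\infty(\overline\Omega)$ is divergence free and vanishes on $\p\Omega$. For some $s<3/2$, the boundary is of class $G^s$, and so is $u_0$ in a neighborhood of $\p\Omega$ in $\overline\Omega$. Both are analytic in a neighborhood of $\Sigma$.
\end{itemize}
Increasing $s$, we assume $s\ge5/4$. It is classical that $\bar u$ and $\bar p$ are smooth on $[0,1]\times\overline\Omega$.

\subsection{Formulation near the boundary}
By the Riemann mapping theorem, a neighborhood in $\overline\Omega$ of each component of $\p\Omega$ is the image of a strip $\{(x,y)\in\mathbb T\times[0,9R]\}$ under a conformal map $\Phi$, with the wall at $y=0$. We write as if there were only one strip. A harmonic function vanishing on a $G^\sigma$ arc is of class $G^\sigma$ up to that arc~\cite{MN,Fri}. Applying this and Hopf's lemma to the function $y$, we see that $\Phi$ is a $G^s$ diffeomorphism which is analytic near $\Sigma$.

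Let $m=|\Phi'|^{-2}$. In the strip we represent a vector field $v$ by $(D\Phi)^Tv\circ\Phi$, and we keep the same letter. This preserves $L^2$ norms and the condition $\dv v=0$. The vorticity is $\omega=m\curl u$, and \eqref{NS} becomes
\begin{equation}\label{NSc}
\p_tu+\mathcal Q(u)+\nabla p=\nu\mathcal Lu,
\end{equation}
where
\[
\mathcal Q(u)=m\,u\cdot\nabla u+\tfrac12|u|^2\nabla m,\qquad
\mathcal Lu=\nabla^\perp(m\curl u)=m\Delta u+(\curl u)\nabla^\perp m .
\]
We also use
\[
Y=y/\e,\qquad \eta=Y/\sqrt t,\qquad \xi=-\e\omega,\qquad q=-\p_Y\xi=\nu\p_y\omega .
\]
Then
\begin{equation}\label{vort}
\PP\xi:=(\p_t+m\,u\cdot\nabla-\nu m\Delta)\xi=0,\qquad q|_{y=0}=-\p_xp|_{y=0}.
\end{equation}
For $\sigma\in\{1,s\}$ we define the domains $D_r=D_r^\sigma$ by
\[
D^s_r=\{0<y<r\},\qquad D^1_r=\{0<y<r,\ \dist(x,\Sigma)<r\}.
\]
We fix $R\le1/9$ so small that $m$ and $u_0$ satisfy \eqref{gev} on $D^\sigma_{9R}$.

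Let $\bar\psi=-\int_0^y\bar u_1$ be the Euler stream function. With a smooth cutoff $\rho(y)$, equal to $1$ for $y\le4R$ and to $0$ for $y\ge5R$, put
\[
\theta=-\nabla^\perp\Bigl(\rho\,e^{-y/\sqrt{\nu\tau}}\bigl(\bar\psi(t)-\bar\psi(0)\bigr)\Bigr),\qquad
U=\bar u+\theta,\qquad w=u-U,\qquad \pi=p-\bar p .
\]
The field $w$ is divergence free, vanishes on $\p\Omega$ and at $t=0$, and solves
\begin{equation}\label{weq}
\p_tw-\nu\mathcal Lw+\nabla\pi=f-\NN,
\end{equation}
where $\NN=\mathcal Q(u)-\mathcal Q(U)$ and $f=\nu\mathcal LU-\p_t\theta-\mathcal Q(U)+\mathcal Q(\bar u)$. In Cartesian variables the same equation holds in all of $\Omega$, with $m=1$.

The operators $Z^\alpha=\p_x^{\alpha_1}y^{\alpha_2}\p_y^{\alpha_2}$ obey the Leibniz rule and
\begin{equation}\label{comm}
\p_yZ^\alpha=(Z^\alpha+\alpha_2Z^{\alpha-e_2})\p_y,\qquad
y\p_yZ^\alpha=Z^\alpha y\p_y=Z^{\alpha+e_2}+\alpha_2Z^\alpha .
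\end{equation}
They commute with dilations in $y$. Since $w_2/y=-\int_0^1\p_xw_1(x,\varsigma y)\,d\varsigma$, it follows that
\begin{equation}\label{hardy}
\|Z^\alpha(w_2/y)\|_{L^b(D_r)}\le2\|Z^\alpha\p_xw_1\|_{L^b(D_r)},\qquad b\in\{2,\infty\}.
\end{equation}
On $D_r$ with $r\ge R$ we have the anisotropic Sobolev inequality
\begin{equation}\label{sob}
\|F\|_{L^\infty}^2\le C\|(F,\p_xF)\|_{L^2}\|(F,\p_xF,\p_yF,\p_y\p_xF)\|_{L^2}.
\end{equation}

\subsection{The Stokes estimate}
Fix finitely many smooth vector fields $\mathcal Z$ which generate all the smooth fields on $\overline\Omega$ tangent to $\p\Omega$. We call them conormal, and we denote by $H^k_{co}$ the corresponding $L^2$ based Sobolev space. The symbol $\DD$ stands for any product of conormal fields and of $t\p_t$.

\begin{lemma}\label{stokes}
Let $v$ be divergence free, vanish on $\p\Omega$ and at $t=0$, and solve $\p_tv-\nu\Delta v+\nabla\Pi=F$ in $\Omega$. Then, whenever the left side is finite,
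\[
\|(\p_tv,\nu\nabla^2v,\nabla\Pi)\|_{L^2(0,t;H^k_{co})}+\e\|\nabla v\|_{L^\infty(0,t;H^k_{co})}\le C_k\|F\|_{L^2(0,t;H^k_{co})}.
\]
\end{lemma}

\begin{proof}
For $k=0$, test with $\p_tv$ and use the $H^2$ estimate for the stationary Stokes system~\cite{Tem}. Next, the field $\mathcal Z\cdot\nabla v-v\cdot\nabla\mathcal Z+(\dv\mathcal Z)v$ is divergence free and vanishes on $\p\Omega$. It solves the same system with the pressure $\mathcal Z\cdot\nabla\Pi$. The force is $\mathcal Z\cdot\nabla F$ plus a combination, with smooth coefficients, of $\p_tv$, $\nabla\Pi$, and $\nu\nabla^jv$ for $j\le2$. We conclude by induction on $k$.
\end{proof}

\begin{remark}\label{reg}
For fixed $\nu$, the solution $u$ is global, smooth for $t>0$, and continuous in $H^2$ up to $t=0$~\cite{Tem}. Moreover, every $\DD w$ lies in $H^1_tL^2\cap L^2_tH^2\subset C_tH^1$, and $\DD\nabla\pi\in L^2_tL^2$. To see this, dilate time and pull $u$ back, by the Piola transform, under the flows of the conormal fields. The transformed problem depends smoothly on the parameters in this class, and the linearized Navier-Stokes operator is invertible there. The implicit function theorem then gives smooth dependence of the transformed solution on the parameters. Thus all the norms below are finite.
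\end{remark}

\section{Main Results}

\subsection{Norms}
Let $\kappa$ be small, let $\lambda\ge1$ be large, and let $T\le R/\lambda$. We consider $t\le T$ and $r\ge R$ such that
\[
d=3R-r-\lambda t>0 .
\]
We denote by $\|\cdot\|_{a,b}$ the norm of $L^a(0,t;L^b(D_r))$, and we abbreviate $\|\cdot\|=\|\cdot\|_{2,2}$. A norm of $Z^nF$ means the maximum of the norms of $Z^\alpha F$ over $|\alpha|=n$. We measure $w$ by
\begin{align*}
E_n(t,r)&=\|Z^nw\|_{\infty,2}+\e\|Z^n\nabla w\|,\\
X_n(t,r)&=\|Z^{n-1}(\p_tw,\nu\nabla^2w,\nabla\pi)\|+\e\|Z^{n-1}\nabla w\|_{\infty,2},
\end{align*}
with $X_0=0$. The weights are $M_n=\tM_n=1$ for $n\le5$ and
\[
M_n(t,r)=\frac{(n-5)!^\sigma}{(\kappa d)^{n-5}},\qquad \tM_n=\sqrt{d/n}\,M_n\qquad\text{for }n\ge6 .
\]
With $N=\lceil2/\e\rceil$, the cumulative norm is
\[
\NORM{w}_T=\frac1{\sqrt\e}\max_{\sigma\in\{1,s\}}\ \max_{n\le N}\ \sup_{t,r}\ \max\Bigl(\frac{E_n}{M_n},\frac{X_n}{\tM_n}\Bigr).
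\]
For every $n$ we have
\begin{equation}\label{Mint}
nM_n\le CM_{n+1},\qquad \int_0^tM_n(t',r)^2\,dt'\le C\lambda^{-1}\tM_n^2 .
\end{equation}
When working at the order $n$ we write $h=d/n$. For $n\ge9$,
\begin{equation}\label{Mshift}
h^{-1}M_{n-1}\le C\kappa M_n,\qquad \kappa n^{1-\sigma}M_{n+1}\le Ch^{-1}M_n,
\end{equation}
and the same holds for $\tM$. Replacing $r$ by $r+h$ changes $M_j$ and $\tM_j$, for $j\le n+1$, by a bounded factor. We use this without comment.

\subsection{Main results}

\begin{theorem}\label{T1}
Assume {\rm(A)}. There exist $\kappa,\lambda,T,\nu_0>0$ such that $\NORM{w}_T\le1$ for all $\nu\le\nu_0$.
\end{theorem}

This uniform bound leads to the inviscid limit.

\begin{theorem}\label{T2}
Assume {\rm(A)}. There exist $T,\nu_0,C>0$ such that, for $\nu\le\nu_0$ and $t\le T$, the solution of \eqref{NS}--\eqref{noslip} satisfies
\begin{gather*}
\|u(t)-\bar u(t)\|_{L^2(\Omega)}\le C\nu^{1/4}t\,(t+\nu)^{1/4},\\
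\|u(t)\|_{L^\infty(\Omega)}+\nu^{1/2}\|\nabla u(t)\|_{L^\infty(\Omega)}+\nu^{1/4}\|\nabla u(t)\|_{L^2(\Omega)}\le C .
\end{gather*}
In particular, $u\to\bar u$ in $L^\infty(0,T;L^b(\Omega))$ for every $b<\infty$. If $\Sigma\ne\p\Omega$, the rate is sharp: $\|u(t)-\bar u(t)\|_{L^2(\Omega)}\ge C^{-1}\nu^{1/4}t^{5/4}$ for $\nu\le t\le T$.
\end{theorem}

\begin{remark}\label{example}
Suppose that a domain and a datum are analytic near the whole boundary, and that $p_0$ is not constant on any boundary component. Then $\Sigma$ is finite. Fix any neighborhood $\mathcal V$ of $\Sigma$. By Schauder estimates, a perturbation of the wall and of the datum which is small in $C^4$ keeps $\Sigma$ inside $\mathcal V$. Hence (A) holds for every such $G^s$ perturbation which vanishes in $\mathcal V$ and respects the divergence and no-slip conditions. Outside $\mathcal V$, the wall and the datum may be nowhere analytic.

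For instance, in the unit disk take $u_0=\nabla^\perp(F(r)\cos\phi)$ with $F=r(1-r^2)^2$. On the circle, $p_0=c+c'\cos2\phi$. Testing the Euler equations with $\nabla(r^2\cos2\phi)$ gives $c'=-\frac12\int_0^1(F'+F/r)^2r\,dr\neq0$, so that $\Sigma$ consists of four points.
\end{remark}

In Sections~\ref{secN}--\ref{secB} we assume that
\begin{equation}\label{H}
\NORM{w}_T\le1 .
\end{equation}
The parameters are chosen in the order $\kappa$, $\lambda$, $n_1$, $T$, $\nu_0$. Here $n_1$ is a large integer which separates low from high orders. Constants $C$ depend only on $\Omega$, $u_0$, and $s$. Constants $C_*$, and those implicit in $\les$, may also depend on $\kappa$, but not on $\lambda$, $n_1$, $T$, $\nu$, or the order $n$.

\section{Estimates for the nonlinearity}\label{secN}

The next lemma isolates the only term that loses a derivative.

\begin{lemma}\label{LN}
Let $n_1\le n\le N$. Then
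\begin{equation}\label{N1}
\|Z^{n-1}\NN\|+\|Z^{n-1}f\|+\|Z^nf\|\les\sqrt{\e/\lambda}\,\tM_n .
\end{equation}
If $|\alpha|=n$ and $W=Z^\alpha w$, then
\begin{equation}\label{N2}
\bigl\|Z^\alpha\NN-m\,u\cdot\nabla W-\one_{\alpha_2=0}\,\e^{-1}\xi W_2\,e_1\bigr\|\les h^{-1}\sqrt{\e/\lambda}\,\tM_n .
\end{equation}
\end{lemma}

We need two auxiliary lemmas. The first one sums the Leibniz expansion of a product of three factors.

\begin{lemma}\label{LW}
Given $C_0$, let $\kappa$ be sufficiently small. For $i\in\{0,1\}$, $J\ge0$, and $n\ge20+2J$,
\[
\sum_{\substack{j+k+l=n\\ k\le l\le n-J}}\frac{n!}{j!\,k!\,l!}\,C_0^jj!^\sigma M_{k+3}M_{l+i}\le C_J\,\kappa^{\min(J,1)}n^{(1-\sigma)J}M_{n+i}.
\]
The same holds with $\tM_{l+i}$ and $\tM_{n+i}$ in place of $M_{l+i}$ and $M_{n+i}$.
\end{lemma}

\begin{proof}
The term with $l=n$ equals $M_{n+i}$, so we may assume $J\ge1$. Note that $(l-5)_+!$ is comparable to $l!\,(l+1)^{-5}$, and that $n+1\le(j+2)(l+1)$. Hence the ratio of a term to $M_{n+i}$ is at most
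\[
C\Bigl(\frac{n!}{j!\,k!\,l!}\Bigr)^{1-\sigma}\frac{C_0^j(j+2)^{10}}{(k+1)^2}(\kappa d)^b,\qquad b=n+i-5-(k-2)_+-(l+i-5)_+ .
\]
If $l+i\ge5$, then $b=j+\min(k,2)$, and otherwise $b\ge n-7$. In both cases $b\ge\max(1,j/2)$. If $l\ge J$, the multinomial coefficient is at least $\binom nJ$, and otherwise $n\le j+2J$. Its power is thus at most $C_Jn^{(1-\sigma)J}(j+2)^J$. Summing in $j$ and $k$ gives $C_J\kappa d\,n^{(1-\sigma)J}$. For $\tM$ there is an additional factor of at most $C(j+2)d^{-1/2}$, which is absorbed in the same way.
\end{proof}

Let $\mathcal G$ be the class of functions such that $|Z^\alpha c|\le C^{|\alpha|+1}|\alpha|!^\sigma$ on $[0,T_0]\times D^\sigma_{3R}$, uniformly in $\nu$. It is stable under products, $\p_x$, and $y\p_y$.

\begin{lemma}\label{LE}
For some $T_0>0$, the functions $U$, $U_2/y$, and $\e\nabla U$ belong to $\mathcal G$, and
\begin{equation}\label{fb}
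\|Z^n(f,\sqrt{\nu\tau}\,\nabla f)(t)\|_{L^2(D_{3R})}\le C^{n+1}n!^\sigma(\nu\tau)^{1/4},\qquad t\le T_0 .
\end{equation}
Also, for every $\DD$,
\begin{equation}\label{fb2}
\|\DD f(t)\|_{L^2(\Omega)}\le C_\DD(\nu\tau)^{1/4},\qquad |\DD(\theta,\theta_2/y,\sqrt{\nu\tau}\,\nabla\theta)|\le C_\DD\,t .
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\bar u$ and $\p_t\bar u$ satisfy \eqref{gev} on $D_{3R}$. This is a local form of a known persistence property~\cite{KV}. In this proof only, we use the weights $M_n$ with $3R$ in place of $R$ and with their own $\kappa,\lambda$, and $\p^\alpha$ means $\p_x^{\alpha_1}(\frac12\p_y)^{\alpha_2}$.

Let $\Lambda_n=\sup_{t,r}\|\p^n\bar u\|_{\infty,2}/M_n$, which is finite. Choose $B\ge1$, independent of $\kappa$ and $\lambda$, with $\Lambda_j\le B$ for $j\le30$. Let $n>30$, and suppose that $\Lambda_j\le B$ for $j<n$. The function $\bar\zeta=\curl\bar u$ solves $\p_t\bar\zeta+\dv(m\bar u\bar\zeta)=0$. By $H^2\subset L^\infty$, Lemma~\ref{LW} with $J=1$, and \eqref{Mshift},
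\[
\|(\p_t+m\bar u\cdot\nabla)\p^{n-1}\bar\zeta\|_{\infty,2}\le CB(B+\Lambda_n)h^{-1}M_n .
\]
Let $\varphi=1$ on $D_r$ and $\varphi=0$ outside $D_{r+h}$, with $|\nabla\varphi|\le C/h$. Since $\int_0^tM_n\le ChM_n/\lambda$, the $L^2$ estimate for the transport equation gives, for small $\kappa$,
\[
\|\varphi\,\p^{n-1}\bar\zeta\|_{\infty,2}\le\bigl(\tfrac14+CB(B+\Lambda_n)/\lambda\bigr)M_n .
\]
The field $v=\varphi\p_x^{n-1}\bar u$ is tangent to the wall, so $\int|\nabla v|^2=\int(\dv v)^2+(\curl v)^2$. Therefore
\[
\|\p_x^n\bar u\|_{\infty,2}\le\|\varphi\,\p^{n-1}\bar\zeta\|_{\infty,2}+C\kappa BM_n .
\]
If $|\alpha|=n$ and $\alpha_2\ge1$, the identity $\p_y\bar u=(\p_x\bar u_2-\bar\zeta,-\p_x\bar u_1)$ gives $2\|\p^\alpha\bar u\|_{\infty,2}\le\|\p^n\bar u\|_{\infty,2}+\|\p^{n-1}\bar\zeta\|_{\infty,2}$. Altogether, $\Lambda_n\le\frac14+C\kappa B+CB(B+\Lambda_n)/\lambda$, whence $\Lambda_n\le B$ for small $\kappa$ and large $\lambda$. This proves \eqref{gev} for $\bar u$ on $D_{4R}$. The field $\p_t\bar u$ is divergence free and tangent to the wall, and its curl now satisfies \eqref{gev}. The div--curl part of the same induction proves \eqref{gev} for $\p_t\bar u$ on $D_{3R}$.

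It follows that $\bar\psi(t)-\bar\psi(0)=t\,y\,b$, where $b$ and $\p_t(tb)$ satisfy \eqref{gev}. Put $\hat y=y/\sqrt{\nu\tau}$. Each component of $\theta/t$, $\theta_2/(ty)$, $\sqrt{\nu\tau}\,\nabla\theta/t$, $\p_t\theta$, and $\nu\nabla^2\theta$ is a finite sum of terms $c\,\hat y^ke^{-\hat y}$, where $c$ satisfies \eqref{gev} uniformly. Cauchy's estimate gives $|y^j\p_y^j(\hat y^ke^{-\hat y})|\le C^{j+1}j!\,e^{-\hat y/4}$. Writing $v\cdot\nabla=v_1\p_x+(v_2/y)\,y\p_y$ in $\mathcal Q$, we obtain
\[
|Z^\alpha(f,\sqrt{\nu\tau}\,\nabla f)|\le C^{|\alpha|+1}|\alpha|!^\sigma(\nu+e^{-\hat y/4}),
\]
and \eqref{fb} follows. The operator $t\p_t$ preserves this structure with smooth coefficients, which gives \eqref{fb2}.
\end{proof}

From now on $T\le T_0$.

\begin{proof}[Proof of Lemma~\ref{LN}]
We have
\[
\NN=m\Bigl(u_1\p_xw+\frac{u_2}y\,y\p_yw+w_1\p_xU+\frac{w_2}y\,y\p_yU\Bigr)+\frac12\bigl(w\cdot(u+U)\bigr)\nabla m .
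\]
Since $u=U+w$, this is a sum of terms $cF$ and $cFF'$, where $c\in\mathcal G$ and $F,F'$ are components of $w$, $\p_xw$, $y\p_yw$, or $w_2/y$. By \eqref{H}, \eqref{comm}--\eqref{sob}, and \eqref{Mint},
\begin{equation}\label{Fb}
\|Z^lF\|_{\infty,2}\le C\sqrt\e M_{l+1},\qquad \|Z^lF\|\le C\sqrt{\e/\lambda}\,\tM_{l+1},\qquad \|Z^kF\|_{\infty,\infty}\le CM_{k+3}
\end{equation}
for $l<N$ and $k\le N-3$. In each Leibniz term we estimate in $L^2$ whichever of $F,F'$ carries more derivatives, and the other factors in $L^\infty$. Lemma~\ref{LW} with $J=0$ gives \eqref{N1} for $\NN$. For $f$ we use \eqref{fb} and $t\le1/\lambda$.

We turn to \eqref{N2}. The terms in which neither $F$ nor $F'$ carries all of $Z^\alpha$ are bounded by Lemma~\ref{LW} with $J=1$ and \eqref{Mshift}. Those in which $Z^\alpha$ falls on an undifferentiated $w$ are at most $C\|W\|$. What remains is
\[
m\,u\cdot\nabla W+m\,Z^\alpha(w_2/y)\,y\p_yu .
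\]
If $\alpha_2\ge1$, then \eqref{comm} and $\dv w=0$ give $Z^\alpha(w_2/y)=-Z^{\alpha-e_2}(\p_xw_1+\alpha_2w_2/y)$, whose norm is at most $Cn\|Z^nw\|$. If $\alpha_2=0$, the last term is $mW_2\p_yu$, and $m\p_yu-\e^{-1}\xi e_1=m(\p_xu_2,-\p_xu_1)$ is bounded.
\end{proof}

\section{Main estimates for the analytic and Gevrey norms}\label{secM}

In this section $n_1\le n\le N$. We use a cutoff $\varphi$ equal to $1$ on $D_r$ and to $0$ outside $D_{r+h}$, with $|\nabla^j\varphi|\le Ch^{-j}$ for $j\le3$. The norms on the right sides are taken over $D_{r+h}$.

\begin{lemma}[\bf Main $X$ norm estimate]\label{LX}
We have $X_n\le(C\kappa+C_*\lambda^{-1/2})\sqrt\e\,\tM_n$.
\end{lemma}

\begin{proof}
Let $|\alpha|=n-1$. Since $y\le1$, we have $\|Z^kF\|\le\|Z^{k-1}\nabla F\|$. Together with \eqref{comm} and $\alpha_2\le h^{-1}$, this gives
\begin{equation}\label{rule}
\|\nabla^j(\varphi Z^\alpha F)-\varphi Z^\alpha\nabla^jF\|\le C\sum_{l=1}^jh^{-l}\|Z^{n-1-l}\nabla^jF\|,\qquad j\le3,
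\end{equation}
and likewise in the norm $\|\cdot\|_{\infty,2}$.

Write $w=\nabla^\perp\psi$ with $\psi=-\int_0^yw_1$, and set $v=\nabla^\perp(\varphi Z^\alpha\psi)$ and $\Pi=\varphi Z^\alpha\pi$. Extended by zero, $v$ is divergence free in $\Omega$, and it vanishes on $\p\Omega$ and at $t=0$. By \eqref{rule} and \eqref{Mshift}, the quantities $\p_tv$, $\nu\nabla^2v$, $\nabla\Pi$, and $\e\nabla v$ differ from $\varphi Z^\alpha$ applied to $\p_tw$, $\nu\nabla^2w$, $\nabla\pi$, and $\e\nabla w$ by at most
\[
C\sum_{l=1}^3h^{-l}X_{n-l}\le C\kappa\sqrt\e\,\tM_n
\]
in the norms appearing in $X_n$. By Lemma~\ref{LW} with $J=1$, the commutators of $Z^\alpha$ with the coefficients of $\nu\mathcal L$ obey the same bound. Hence
\[
\|\p_tv-\nu\mathcal Lv+\nabla\Pi-\varphi Z^\alpha(f-\NN)\|\le C\kappa\sqrt\e\,\tM_n .
\]
We conclude by Lemma~\ref{stokes} with $k=0$ and \eqref{N1}.
\end{proof}

The energy estimate leaves one term, which we call the stretching term:
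\[
B_n(t)=\frac1\e\int_0^t\!\!\int_{\{y<R\}}\xi\,\p_x^nw_1\,\p_x^nw_2 .
\]

\begin{lemma}[\bf Main $E$ norm estimate]\label{LEn}
For $|\alpha|=n$ and $t'\le t$,
\[
\frac12\|Z^\alpha w(t')\|_{L^2(D_r)}^2+\nu\int_0^{t'}\!\!\int_{D_r}m|Z^\alpha\nabla w|^2+\iota B_n(t')\le(C\kappa+C_*\lambda^{-1/2})\,\e M_n^2,
\]
where $\iota=1$ if $\sigma=s$, $\alpha_2=0$, and $n<N$, while $\iota=0$ otherwise.
\end{lemma}

\begin{proof}
Apply $Z^\alpha$ to \eqref{weq} and test with $\varphi^2W$, where $W=Z^\alpha w$ vanishes on the wall. Since $\|Z^nw\|\le C\sqrt{\e/\lambda}\,\tM_n$ and $\tM_n^2=hM_n^2$, every term which is at most
\begin{equation}\label{acc}
C_*h^{-1}\sqrt\e\,\tM_n\|Z^nw\|
\end{equation}
may be moved to the right side. This covers $Z^\alpha f$ and the error in \eqref{N2}. It also covers the transport term, which equals $-\frac12\iint u\cdot\nabla(m\varphi^2)|W|^2$.

For the pressure we use
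\[
Z^\alpha\nabla\pi=\nabla Z^\alpha\pi-\alpha_2Z^{\alpha-e_2}\p_y\pi\,e_2,\qquad \dv W=-\alpha_2Z^{\alpha-e_2}\p_xw_1,\qquad \|Z^\alpha\pi\|\le X_n .
\]
After an integration by parts, its contribution is also of the size \eqref{acc}.

By \eqref{comm} and Lemma~\ref{LW}, $\nu Z^\alpha\mathcal Lw$ differs from $\nu\dv Z^\alpha(m\nabla w)$ by a term of norm at most $Cn\sqrt\e\,\tM_n$. We integrate by parts and write
\[
Z^\alpha(m\nabla w)=mZ^\alpha\nabla w+S_1,\qquad \nabla(\varphi^2W)=\varphi(\varphi Z^\alpha\nabla w+S_2).
\]
Here $\e\|S_1\|\le C\kappa\sqrt\e M_n$ by Lemma~\ref{LW}, and $\e\|S_2\|\le Ch^{-1}E_{n-1}\le C\kappa\sqrt\e M_n$. By \eqref{H}, we obtain the dissipation up to an error $C\kappa\e M_n^2$.

If $\alpha_2=0$, there remains $\e^{-1}\iint\varphi^2\xi W_1W_2$ on the left side. By \eqref{Fb},
\begin{equation}\label{yxi}
|y\,\xi|\le C\e .
\end{equation}
Let $n<N$. If $\sigma=s$, then \eqref{yxi} shows that this term differs from $B_n(t')$ by at most $C\|W\|^2$. If $\sigma=1$, then \eqref{hardy} bounds it by $C\|Z^{n+1}w\|\|W\|$, which is of the size \eqref{acc} by \eqref{Mshift}. Finally, if $n=N$, we use $\e^{-1}\le h^{-1}$ and $|\xi|\les1$. The last bound is contained in \eqref{low2} below, whose proof does not rely on this section.
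\end{proof}

\section{The Sobolev norm estimate}\label{secS}

We now show that \eqref{H} improves itself at every fixed order. We then deduce that the boundary layer is concave away from $\Sigma$.

\begin{lemma}\label{Llow}
For every $\DD$ and all sufficiently small $\nu$, with constants depending on $\DD$,
\begin{gather}
\bigl\|\bigl(\DD\p_tw,\ \nu\DD\nabla^2w,\ \DD\nabla\pi,\ \e t^{-1/2}\DD\nabla w,\ t^{-1}\DD w\bigr)(t)\bigr\|_{L^2(\Omega)}\les(\nu\tau)^{1/4},\label{low1}\\
|\DD(u-\bar u)|\les\tau,\qquad \e|\DD\nabla u|\les\sqrt\tau\qquad\text{in }\Omega.\label{low2}
\end{gather}
In the strip, $|\DD\p_x\pi|\les\sqrt\e$ and
\begin{equation}\label{low3}
|\DD q|+\sqrt t\,|\p_Yq|\les1\qquad\text{for }t\ge\nu .
\end{equation}
\end{lemma}

\begin{proof}
Below, $k\ge2$ is arbitrary but fixed, and $\nu$ is so small that $N$ exceeds all the orders which occur. By \eqref{H} and \eqref{Fb}, on $\{y<R\}$ the conormal derivatives of $w$ are $\mathcal O(\sqrt\e)$ in $L^2$ and $\mathcal O(1)$ in $L^\infty$.

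To extend this to the interior, let $v=u-\bar u$. In Cartesian variables, $\tilde\omega=\curl v$ solves
\[
\p_t\tilde\omega+u\cdot\nabla\tilde\omega-\nu\Delta\tilde\omega=(\nu\Delta-v\cdot\nabla)\curl\bar u .
\]
Let $\rho_0$ vanish on $\{y\le R/4\}$ and equal $1$ outside $\{y\le R/2\}$, and put $I=\|\rho_0\tilde\omega\|_{H^k}$. The div--curl estimate for $\rho_0v$ bounds the $H^{k+1}$ norm of $v$ on the support of $\rho_0$ by $C_*(I+\sqrt\e)$. The commutators with $\rho_0$ are supported where $v$ is already controlled. The $H^k$ energy estimate thus gives $I'\les(1+I)(I+\sqrt\e)$. Since $I(0)=0$, we get $I\les\sqrt\e$ for small $\nu$. The two bounds on $w$ therefore hold in all of $\Omega$, and the structure of $\NN$ yields
\[
\|\NN\|_{H^k_{co}}\les\|w\|_{H^{k+1}_{co}}\les\sqrt\e .
\]

Put $\ell=(\nu\tau)^{1/4}$. Lemma~\ref{stokes} and \eqref{fb2} give $\|w(t)\|_{H^{k+1}_{co}}\les t\sqrt\e\le\ell$. Applying the lemma again, we obtain the case $i=0$ of
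\begin{equation}\label{wi}
\|(\p_tw^i,\nu\nabla^2w^i,\nabla\pi^i)\|_{L^2(0,t;H^k_{co})}+\e\|\nabla w^i\|_{L^\infty(0,t;H^k_{co})}\les\sqrt t\,\ell,
\end{equation}
where $(w^i,\pi^i)=(t\p_t)^i(w,\pi)$. By integration in time, \eqref{wi} implies $\|w^i\|_{H^k_{co}}\les t\ell$. By \eqref{sob}, the conormal derivatives of $w^i$ are then $\mathcal O(\tau)$ in $L^\infty$.

Suppose that \eqref{wi} holds for all indices less than $i$ and all $k$. Then $w^i=t\p_tw^{i-1}$ is $\mathcal O(\sqrt t\,\ell)$ in $L^2(0,t;H^{k+1}_{co})$. It solves the Stokes system with the force $(t\p_t)^i(f-\NN)$ plus a combination of $\p_tw^j$ with $j<i$. Each product in $(t\p_t)^i\NN$ contains at most one factor $w^i$, which we estimate in $L^2$. Lemma~\ref{stokes} gives \eqref{wi} for $i$.

The inequality $t\|F(t)\|_{L^2}^2\le2\int_0^t\|(F,t'\p_tF)\|_{L^2}^2\,dt'$ now yields \eqref{low1}. The bounds \eqref{low2}, and the one for $\p_x\pi$, follow from \eqref{sob} and \eqref{fb2}. Lastly, \eqref{NSc} and \eqref{vort} read
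\[
-q=\p_tu_1+\mathcal Q(u)_1+\p_xp,\qquad -m\p_Yq=\p_t\xi+m\,u\cdot\nabla\xi-\nu m\p_x^2\xi,
\]
so that \eqref{low3} follows from \eqref{low2}.
\end{proof}

On each component of $\{\dist(x,\Sigma)\ge R/8\}$, the derivative $\p_xp_0|_{y=0}$ has a fixed sign and is bounded away from zero. The reflection $(x,u_1)\mapsto(-x,-u_1)$ preserves the form of the equations and the integrand of $B_n$. We may thus argue on each component as if $\p_xp_0<0$. By \eqref{vort} and Lemma~\ref{Llow}, for small $T$ and $\nu$ we then have
\begin{equation}\label{wall}
q|_{y=0}\ge c_0>0\qquad\text{for }\dist(x,\Sigma)\ge R/8,\quad 0<t\le T .
\end{equation}

\begin{lemma}\label{Lconc}
There is $c>0$, with $c^{-1}\les1$, such that for small $T$ and $\nu$,
\begin{equation}\label{conc}
\sqrt t\,q\ge c\,\xi-C_*\e,\qquad -C_*\e\le\xi\le C_*\bigl(\sqrt t\,e^{-c\eta}+\e\bigr)
\end{equation}
whenever $\nu\le t\le T$, $\dist(x,\Sigma)\ge R/2$, and $y\le R/8$.
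\end{lemma}

\begin{proof}
Let $\PP'=\PP-\nu(\p_ym)\p_y+\p_y(mu_2)$, and note that $\p_y(mu_2)$ is bounded. Differentiating \eqref{vort} and using $\e\p_y(mu_1)=\xi+\mathcal O(\e)$, we get
\[
\PP'q=\e\p_y(mu_1)\p_x\xi-\e\nu(\p_ym)\p_x^2\xi=\mathcal O(|\xi|+\e).
\]
The function $q$ is smooth for $t>0$ and continuous in $L^2$ at $t=0$. Hence the weak maximum principle, which is proved by an $L^2$ estimate of the negative part, applies to it. Since $q$ is bounded at $y=0$, at $y=R$, and at $t=0$, we obtain $|q|\les1$ for $y\le R$. Consequently,
\[
\PP'\xi=\e(\p_ym)q+\p_y(mu_2)\xi=\mathcal O(|\xi|+\e).
\]

Fix $x_0$ with $\dist(x_0,\Sigma)\ge R/2$. Let $Q_j=\{|x-x_0|<jR/8,\ 0<y<jR/8\}$ and
\[
\Xi_j=e^{(\Lambda t-jR/8)/\e}\bigl(e^{(x-x_0)/\e}+e^{(x_0-x)/\e}+e^{y/\e}\bigr).
\]
For a large constant $\Lambda\les1$ we have $\PP\Xi_j\ge0$ and $\PP'\Xi_j\ge0$. Also, $\Xi_j\ge1$ on the sides and the top of $Q_j$. If $\Lambda T\le R/16$, then $\Xi_j\les\e$ on $Q_{j-1}$, and $\p_Y\Xi_j\les\e$ on the wall.

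The function $\xi+C_*\e+C_*\Xi_3$ is a supersolution for $\PP$. It is nonnegative at $t=0$ and on the sides and the top of $Q_3$. By \eqref{wall} its $y$ derivative is negative on the wall, so it has no minimum there. Thus $\xi\ge-C_*\e$ on $Q_2$.

Next, fix $t_1\in[\nu,T]$. For $t\le t_1$ put $b=b_0(t+t_1)^{-1/2}$ and $F=q-b\xi$. Since $|\xi|\les\sqrt\tau$, the function $F$ is bounded, and by \eqref{wall} it is nonnegative on the wall if $b_0$ is a small constant. Initially, $F\ge-C_*\e t_1^{-1/2}$. On $Q_2$ we have $|\xi|\le\xi+2C_*\e$, and hence, for small $T$,
\[
\PP'F=\frac{b\,\xi}{2(t+t_1)}+\mathcal O\bigl((1+b)(|\xi|+\e)\bigr)\ge-C_*\e t_1^{-3/2}.
\]
The maximum principle shows that $F+C_*\e t_1^{-3/2}(t+t_1)e^{C_*t}+C_*\Xi_2\ge0$ on $Q_2$. On $Q_1$ at $t=t_1$, this is the first inequality in \eqref{conc}. Since $\sqrt t\,q=-\p_\eta\xi$, integrating it gives the upper bound for $\xi$.
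\end{proof}

\section{Estimate for the stretching term}\label{secB}

Throughout this section $\sigma=s$ and $r=R$, so that $R\le d\le2R$.

\begin{lemma}\label{LB}
For $n_1\le n<N$ we have $-B_n(t)\le C_*\lambda^{-1/2}\e M_n(t,R)^2$.
\end{lemma}

The proof consists of finding a weighted enstrophy whose production is $B_n$, up to small errors. Set
\[
\vartheta=\tfrac14\bigl(\tfrac32-s\bigr)\le\tfrac1{16},\qquad K=\lceil2/\vartheta\rceil,\qquad j_0=20/\vartheta,
\]
and take $n_1$ so large that $n_1^{-\vartheta}\le\lambda^{-1/2}$. For $n_1/2\le n<N$ we have $\e\le2/n$, and we put
\[
\delta=n^{\vartheta-1/2},\qquad L=n^\vartheta,\qquad \mu=(nt)^{-1/2},\qquad g=\one_{\eta<L}\int_Y^{L\sqrt t}\xi\,dY' .
\]
Let $\gamma(x)\in[0,1]$ be smooth, equal to $0$ for $\dist(x,\Sigma)\le R/2$ and to $1$ for $\dist(x,\Sigma)\ge R$. Define the cutoffs
\[
\chi_0=\min\bigl(1,\sqrt n\,(t-n^{-3/4})_+\bigr),\qquad \chi=\chi_0\min(1,Y/\delta)\min\bigl(1,(2-\eta/L)_+\bigr),\qquad \beta=\chi^K,
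\]
and the weight
\[
a=a_n=\gamma^2\beta^2A,\qquad A=\frac{g+t\mu}{q+\mu}.
\]
On the support of $a$ we have $t\ge n^{-3/4}\ge\nu$ and $Y\le2L\sqrt t$, so \eqref{low3} and \eqref{conc} apply.

\begin{lemma}\label{La}
The weight has the following properties.
\begin{itemize}
\item[(a)] On the support of $\gamma\beta$ we have $q+\mu\ge\mu/2$, $t\mu/2\le g+t\mu\les t$, and $A\les t$. For some constant $c_1\in(0,1)$ we have $A\gtrsim t$ there if $\eta\le c_1$.
\item[(b)] $|\p_ta|+|\p_xa|+|y\p_ya|+\nu|\nabla\sqrt a|^2\les na+n^{-2}+\one_{D^1_R}$.
\item[(c)] $\sqrt{a_n}\les\sqrt{a_j}+n^{-2}$ if $n\ge n_1$, $|j-n|\le j_0$, and $j<N$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For large $n$, the quantity $\e L/\sqrt t$ is much smaller than $\mu$. By \eqref{conc}, $q\ge-C_*\e/\sqrt t$ and $g\ge-C_*\e L\sqrt t$, which gives the lower bounds for $q+\mu$ and $g+t\mu$. We integrate $c\xi\le-\sqrt t\,\p_Y\xi+C_*\e$ and then use this inequality once more, obtaining
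\[
g\le c^{-1}\sqrt t\,\xi+C_*\e L\sqrt t\le c^{-2}tq+C_*\e L\sqrt t .
\]
Thus $A\les t$, and $g+t\mu\les t$ because $q+\mu\les1$. By \eqref{wall} and \eqref{low3}, $q\ge c_0/2$ for $\eta\le3c_1$ if $c_1$ is small. Since $\xi\ge-C_*\e$, we get $\xi\gtrsim\sqrt t$ for $\eta\le2c_1$, and then $g\gtrsim t$ for $\eta\le c_1$.

(b) By \eqref{low2}, $|\p_tg|+|\p_xg|\les L$ and $|\p_Yg|\les\sqrt t$. With (a) and \eqref{low3}, this gives
\[
|\p_t\log A|+|\p_x\log A|\les\frac L{t\mu}\le n,\qquad |\p_Y\log A|\les\frac1{\mu\sqrt t}=\sqrt n,
\]
and so $|Y\p_Y\log A|\les n$. For the cutoff,
\[
|\p_t\beta^2|+|Y\p_Y\beta^2|+|\p_Y\beta|^2\les n^{1-2\vartheta}\chi^{2K-2}\le n\beta^2+n^{-2},
\]
as one sees by separating $\chi\ge n^{-\vartheta}$ from $\chi<n^{-\vartheta}$. The terms containing $\gamma'$ are supported in $D^1_R$.

(c) We display the dependence on the order by a superscript. We have $\chi^{(n)}\le C\chi^{(j)}+C/n$, so either $\beta^{(n)}\les n^{-2}$ or $\beta^{(n)}\les\beta^{(j)}$. In the second case $|g^{(n)}-g^{(j)}|\les t\,n^{\vartheta-1}$, which is much smaller than $t\mu$. Hence $A^{(n)}\les A^{(j)}$.
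\end{proof}

Let $z=\e\curl w$ and $z_j=\p_x^jz$. We introduce the finite quantity
\[
\Theta=\max_{n_1/2\le n<N}\ \sup_{t\le T}\frac{V_n}{\sqrt\e M_n},\qquad V_n=\|\sqrt{a_n}\,z_n\|_{\infty,2}+\e\|\sqrt{a_n}\,\nabla z_n\| .
\]
From now on fix $n$ with $n_1\le n<N$, and put $P_j=\sqrt{\e/n}\,M_j$. For $|j-n|\le j_0$, the number $P_{j+1}$ is comparable to $n^sP_j$. If also $j<N$, then \eqref{H}, \eqref{Mint}, and Lemma~\ref{La}(c) give
\begin{gather}
\|\p_x^jw\|\les\lambda^{-1/2}P_j,\qquad \|z_j\|\les\sqrt n\,P_j,\qquad \|\p_x^jw_2/y\|+\e\|\nabla z_j\|\les P_{j+1},\label{b1}\\
\|\sqrt a\,z_j\|\les(1+\Theta)\lambda^{-1/2}P_j,\qquad \e\|\sqrt a\,\nabla z_j\|\les(1+\Theta)\sqrt n\,P_j .\label{b2}
\end{gather}
The part $\sigma=1$ of \eqref{H} is stronger by the factor $(n-5)!^{1-s}$, so that
\begin{equation}\label{core}
\|(z_n,\p_x^nw,\p_x^{n+1}w)\|_{L^2((0,t)\times D^1_R)}\les P_n .
\end{equation}
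Analyticity enters this section only through \eqref{core}.

Let $\zeta=\e m\curl U\in\mathcal G$, so that $mz+\zeta=-\xi$. Taking the curl of \eqref{weq} gives
\begin{equation}\label{zeq}
\p_tz_j-\nu\Delta\p_x^j(mz)+\mathcal T_j=0,\qquad \mathcal T_j=\p_x^j\bigl(u\cdot\nabla(mz)+w\cdot\nabla\zeta-\e\curl f\bigr).
\end{equation}
We claim that, for $j$ as above,
\begin{equation}\label{T}
\mathcal T_j=\sum_{l<14}\binom jl\Bigl(\p_x^l(mu)\cdot\nabla z_{j-l}+\p_x^l(u\cdot\nabla m)\,z_{j-l}-\p_x^{j-l}w\cdot\nabla\p_x^l\xi\Bigr)+\mathcal R_j,\qquad \|\mathcal R_j\|\les P_j .
\end{equation}
Indeed, the force is bounded by \eqref{fb}. The rest is $\p_x^j$ of a sum of products $cF$, $cF'$, and $cFF'$, with $c\in\mathcal G$, $F\in\{w_1,w_2/y\}$, and $F'\in\{z,\p_xz,y\p_yz\}$. The sum in \eqref{T} collects the Leibniz terms in which $F$ or $F'$ carries more than $j-14$ derivatives. For the other terms we use \eqref{Fb} and the bounds
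\[
\|\p_x^lF'\|\le C\sqrt\e M_{l+1},\qquad \|\p_x^kF'\|_{2,\infty}\le CM_{k+3},
\]
which follow from \eqref{H} and \eqref{sob}. By Lemma~\ref{LW} with $J=14$, these terms add up to at most $Cn^{-7/2}\sqrt\e M_{j+1}\les P_j$.

The weight $a$ gives no control in the sublayer $\{Y<\delta\}$. To estimate the velocity there, let
\[
\varrho=\gamma\sqrt t\,\chi_0^K,\qquad \langle F\rangle=\delta^{-1/2}\|\one_{Y<2\delta}\,\varrho F\| .
\]
The next lemma gains a factor $\sqrt\delta$ over \eqref{b1}. This gain is what allows every $s<3/2$.

\begin{lemma}\label{Lsub}
If $n\le1/\e$, then $\langle\p_x^jw_1\rangle\les(1+\Theta)P_j$ for $j\in\{n,n+1\}$.
\end{lemma}

Its proof rests on a one-dimensional inequality in which the pressure does not appear.

\begin{lemma}\label{L1d}
Let $m_0>0$. Suppose that $\p_t\su-\p_Y^2\sv=c(t)+F$ for $0<Y<2\delta$, with $\su|_{t=0}=0$ and $\sv|_{Y=0}=0$. Then, in the norm of $L^2((0,t)\times(0,2\delta))$,
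\[
\|\su\|\le C\bigl(\|\one_{Y>\delta}\su\|+\|\sv-m_0\su\|+\delta^2\|F\|\bigr),
\]
where $C$ depends only on upper and lower bounds for $m_0$.
\end{lemma}

\begin{proof}
By scaling, let $\delta=1$. Choose a smooth $\phi$ equal to $1$ on $[0,1]$ and to $0$ near $2$, and put
\[
\mathcal KF(Y)=\int_Y^2(Y'-Y)\phi(Y')\,\p_YF(Y')\,dY' .
\]
This operator annihilates constants. Write $|\cdot|$ for the norm of $L^2(0,2)$. Integration by parts gives
\[
|\mathcal KF|\le C|F|,\qquad |\p_Y\mathcal K\su-\phi\su|\le C|\one_{Y>1}\su|,\qquad |\mathcal K\p_Y^2\sv-\p_Y(\phi\sv)|\le C|\one_{Y>1}\sv| .
\]
Apply $\mathcal K$ to the equation and test with $\mathcal K\su$. Since $\sv|_{Y=0}=0$, there is no boundary term, and
\[
\frac12\frac d{dt}|\mathcal K\su|^2+m_0|\phi\su|^2\le C|\su|\bigl(|\one_{Y>1}\su|+|\sv-m_0\su|+|F|\bigr).
\]
It remains to integrate in time and to use $|\su|\le|\phi\su|+|\one_{Y>1}\su|$.
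\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lsub}]
All the indices below are within $j_0$ of $n$, and hence less than $N$. Put
\[
\su_j=-\int_0^Yz_j\,dY',\qquad \sv_j=-\int_0^Y\p_x^j(mz)\,dY',\qquad S_j=\frac{\langle\p_x^jw_1\rangle+\langle\su_j\rangle+\langle\sv_j\rangle}{P_j}.
\]
By \eqref{b1} and Lemma~\ref{LW}, $S_j\les n$. We prove that
\begin{equation}\label{rec}
S_j\les S_j^*:=1+\Theta+n^{-\vartheta}\max_{|i-j|\le14}S_i .
\end{equation}
Iterating this $\lceil1/\vartheta\rceil$ times gives the lemma. The small factor in \eqref{rec} comes from
\begin{equation}\label{gain}
\e\delta P_{j+1}+(\e\delta)^2P_{j+2}+\delta^3P_{j+1}+n^lP_{j-l}\les n^{-\vartheta}P_j,\qquad 1\le l<14 .
\end{equation}
Incompressibility gives
\begin{equation}\label{inc}
\langle\p_x^jw_2\rangle\le C\e\delta\langle\p_x^{j+1}w_1\rangle,\qquad \langle\su_j-\p_x^jw_1\rangle\le C(\e\delta)^2\langle\p_x^{j+2}w_1\rangle,
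\end{equation}
and both right sides are $\les S_j^*P_j$.

\emph{The region $\delta<Y<2\delta$.} The divergence free field $W=\p_x^jw$ satisfies the Rellich identity
\[
W_1\curl W=\p_x(W_1W_2)-\tfrac12\p_y(W_1^2-W_2^2).
\]
On the support of $\varrho$ we have $c_1\sqrt t\ge4\delta$. Let $k$ be the continuous piecewise linear function of $Y$ which vanishes outside $[\delta,c_1\sqrt t]$ and has its peak $k=1$ at $Y=2\delta$. Multiplying the identity by $\e\varrho^2k$ gives
\[
\frac12\iint\varrho^2\p_Yk\,(W_1^2-W_2^2)=\iint\varrho^2k\,W_1z_j+\e\iint\p_x(\varrho^2)\,k\,W_1W_2 .
\]
For $Y>2\delta$ we have $\varrho^2|\p_Yk|\les1$, and Lemma~\ref{La}(a) gives $\varrho^2k\les\sqrt a$. Therefore
\begin{equation}\label{outer}
\langle\one_{Y>\delta}W_1\rangle^2\le\langle W_2\rangle^2+C_*\|W\|\bigl(\|W\|+\|\sqrt a\,z_j\|\bigr)\les(S_j^*P_j)^2 .
\end{equation}

\emph{The region $Y<2\delta$.} Integrating \eqref{zeq} in $Y$, we find
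\[
\p_t\su_j-\p_Y^2\sv_j=c(t,x)+\nu\sv_{j+2}+\int_0^Y\mathcal T_j\,dY' .
\]
For each $x$ we apply Lemma~\ref{L1d} to $\varrho\su_j$ and $\varrho\sv_j$, with $m_0=m(x,0)$. In estimating its right side we use
\begin{equation}\label{ibp}
\Bigl\langle\int_0^Yb\,z_i\,dY'\Bigr\rangle\le C\sup_{Y<2\delta}\bigl(|b|+\delta|\p_Yb|\bigr)\langle\su_i\rangle,
\end{equation}
which follows by integration by parts.

Expand $\p_x^j(mz)-m_0z_j$ by the Leibniz rule. We apply \eqref{ibp} to the terms with fewer than $14$ derivatives on $m$, and Lemma~\ref{LW} to the others. This gives
\[
\langle\sv_j-m_0\su_j\rangle\les\e\delta\langle\su_j\rangle+\sum_{1\le l<14}n^l\langle\su_{j-l}\rangle+P_j\les S_j^*P_j .
\]
By \eqref{gain}, $\delta^2\langle\nu\sv_{j+2}\rangle\les S_j^*P_j$. The additional source $\su_j\p_t\varrho$ contributes at most the same amount, because $|\p_t\varrho|\les n^{3/4}\varrho+n^{-2}$ and $\delta^2n^{3/4}\le n^{-\vartheta}$.

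For $\mathcal T_j$ we use \eqref{T}. By \eqref{low2}, \eqref{low3}, and the no-slip condition, for $l<14$ and $t\ge\nu$,
\[
|\p_x^l(mu_1)|+\e^{-1}|\p_x^l(mu_2)|+|y\p_y\p_x^l\xi|\les Y,\qquad |\p_Y(mu_1)|\les1 .
\]
By \eqref{ibp}, the term $mu_1z_{j+1}$ contributes at most $C_*\delta^3\langle\su_{j+1}\rangle\les S_j^*P_j$. By \eqref{b1}, each of the other terms has norm $\les\delta n^{3/2}P_j$ on $\{Y<2\delta,\ t\ge\nu\}$. It thus contributes at most $C_*\delta^{7/2}n^{3/2}P_j\les P_j$, since $\vartheta\le1/14$.

Together with \eqref{inc} and \eqref{outer}, Lemma~\ref{L1d} now gives $\langle\su_j\rangle\les S_j^*P_j$. The same bound follows for $\sv_j$ and $\p_x^jw_1$, and \eqref{rec} is proven.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LB}]
Note that $nP_n^2=\e M_n^2$. We call a quantity \emph{small} if its absolute value is $\les(1+\Theta)^2\lambda^{-1/2}nP_n^2$. Let $W=\p_x^nw$. We test \eqref{zeq}, for $j=n$, with $az_n$. There are no boundary terms, since $a$ vanishes on the wall and at $t=0$.

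The time derivative and the term $mu\cdot\nabla z_n$ produce $\iint(\p_ta+u\cdot\nabla(ma))z_n^2$. This is small by $|u_2|\les y$, Lemma~\ref{La}(b), and \eqref{b1}--\eqref{core}. For the same reason $\nu\|z_n\nabla\sqrt a\|^2\les(1+\Theta)^2\lambda^{-1}nP_n^2$. We also have
\[
\e\bigl\|\sqrt a\,\bigl(\nabla\p_x^n(mz)-m\nabla z_n\bigr)\bigr\|\les(1+\Theta)n^{1-s}\sqrt n\,P_n .
\]
Here we used \eqref{b2} for the terms $\binom nl\p_x^lm\nabla z_{n-l}$ with $1\le l<14$, and Lemma~\ref{LW} for those with $l\ge14$ and for $\e\p_x^n(z\nabla m)$. Hence the viscous term equals $\nu\|\sqrt{ma}\,\nabla z_n\|^2$ up to a small error.

In \eqref{T} we single out the term $-W_2\p_y\xi=\e^{-1}qW_2$. On the support of $a$ we have $|\p_x^l(mu_2)|\les\e L$, while $|\p_x^{l+1}\xi|+|y\p_y\p_x^l\xi|\les1$. So \eqref{b1} and \eqref{b2} give
\[
\bigl\|\sqrt a\,\bigl(\mathcal T_n-mu\cdot\nabla z_n-\e^{-1}qW_2\bigr)\bigr\|\les(1+\Theta)nP_n,
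\]
and the product of this with $\|\sqrt a\,z_n\|$ is small. We have shown that
\begin{equation}\label{enst}
\frac12\int a\,z_n^2(t)+\nu\|\sqrt{ma}\,\nabla z_n\|^2+B'\quad\text{is small, where}\quad B'=\iint a\,q\,W_2\curl W .
\end{equation}

We claim that $B_n+B'$ is small. If $n>1/\e$, both terms are small separately, since $|\xi|+|q|\les1$. Let $n\le1/\e$, and put $H=\gamma^2\beta^2(g+t\mu)$, so that $aq=H-\mu a$. We use repeatedly that $\delta P_{n+1}\les n^{1-3\vartheta}P_n$. Since $\mu Y\sqrt a\les\delta$, the term
\[
\Bigl|\iint\mu a\,W_2\curl W\Bigr|\les\delta\,\|W_2/y\|\,\|\sqrt a\,z_n\|
\]
is small. The identity $W_2\curl W=\frac12\p_x(W_2^2-W_1^2)-\p_y(W_1W_2)$ gives
\[
\iint HW_2\curl W=\frac1\e\iint\p_YH\,W_1W_2+\frac12\iint\p_xH\,(W_1^2-W_2^2),
\]
and the last integral is small because $|\p_xH|\les L$. The part of $B_n$ with the factor $1-\gamma^2$ is small by \eqref{yxi}, \eqref{hardy}, and \eqref{core}. Since $\p_Yg=-\one_{\eta<L}\,\xi$, the sum $B_n+B'$ equals, up to a small error,
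\begin{equation}\label{left}
\frac1\e\iint\gamma^2\Bigl((1-\one_{\eta<L}\beta^2)\,\xi+(g+t\mu)\,\p_Y\beta^2\Bigr)W_1W_2 .
\end{equation}

The factor $1-\one_{\eta<L}\beta^2$ vanishes unless $t\le2n^{-1/2}$, or $Y\le\delta$, or $\eta\ge L$. In each of these cases
\[
|\xi|\les\e+\delta/Y .
\]
In the first two cases this follows from \eqref{low2}. In the third it follows from \eqref{conc} if $y\le R/8$, and from \eqref{yxi} otherwise. For $Y>\delta$, the derivative $\p_Y\beta^2$ vanishes unless $\eta\ge L$, and there $g=0$ and $t\mu|\p_Y\beta^2|\les\delta/Y$. These parts of \eqref{left} are at most $C_*\|W\|(\|W\|+\delta\|W_2/y\|)$, which is small.

Finally, for $Y<\delta$ we have $\gamma^2(g+t\mu)|\p_Y\beta^2|\les\varrho^2/\delta$. By \eqref{inc} and Lemma~\ref{Lsub}, this last part of \eqref{left} is at most
\[
C_*\e^{-1}\langle W_1\rangle\langle W_2\rangle\les\delta\,\langle\p_x^nw_1\rangle\langle\p_x^{n+1}w_1\rangle\les(1+\Theta)^2\delta P_nP_{n+1},
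\]
which is small as well. The claim is proven, and \eqref{enst} becomes
\begin{equation}\label{fin}
\frac12\int a\,z_n^2(t)+\nu\|\sqrt{ma}\,\nabla z_n\|^2\le B_n(t)+C_*(1+\Theta)^2\lambda^{-1/2}\e M_n^2 .
\end{equation}

Lemma~\ref{LEn} bounds $B_n$ from above. Since $M_n$ increases in time, we obtain
\[
V_n^2\le(C\kappa+C_*\lambda^{-1/2})(1+\Theta)^2\e M_n^2\le\tfrac14(1+\Theta)^2\e M_n^2,\qquad n_1\le n<N,
\]
for small $\kappa$ and large $\lambda$. For $n_1/2\le n<n_1$, \eqref{low1} gives $V_n\le\sqrt\e$ if $T$ is small. Thus $\Theta\le\max(1,(1+\Theta)/2)$, that is, $\Theta\le1$. The lemma now follows from \eqref{fin}, whose left side is nonnegative.
\end{proof}

\section{Inviscid limit}

\subsection{Closing the a priori estimates}

\begin{proof}[Proof of Theorem~\ref{T1}]
Assume \eqref{H}. Since $M_n(t',R)\le M_n(t,r)$ for $t'\le t$, Lemmas~\ref{LX}, \ref{LEn}, and~\ref{LB} give
\[
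\frac{X_n}{\sqrt\e\,\tM_n}+\frac{E_n^2}{\e M_n^2}\le C\kappa+C_*\lambda^{-1/2},\qquad n_1\le n\le N,\quad \sigma\in\{1,s\}.
\]
We choose $\kappa$, and then $\lambda$, so that the right side is at most $1/4$ and the earlier conditions on them hold. Next we fix $n_1$ as required in Sections~\ref{secN}--\ref{secB}. For $n<n_1$, \eqref{low1} gives $E_n+X_n\le C(\kappa,n_1)\sqrt{\e T}$, while $M_n,\tM_n\ge1$. Hence there are $T,\nu_0>0$ such that, for all $\nu\le\nu_0$ and $T'\le T$,
\[
\NORM{w}_{T'}\le1\quad\text{implies}\quad\NORM{w}_{T'}\le\tfrac12 .
\]
For fixed $\nu$ the norm involves finitely many derivatives. By Remark~\ref{reg}, it is continuous in $T'$ and vanishes at $T'=0$. Therefore $\NORM{w}_T\le1/2$.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem~\ref{T2}]
By Theorem~\ref{T1}, Lemma~\ref{Llow} applies on $[0,T]$. Since $u-\bar u=w+\theta$, the upper bounds follow from \eqref{low1}, \eqref{low2}, and the formula for $\theta$. Convergence in $L^b$ follows by interpolation.

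If $\Sigma\ne\p\Omega$, choose a closed arc of the wall on which $\p_xp_0\ne0$. There $|u-\bar u|=|\bar u_1|=t|\p_xp_0|+\mathcal O(t^2)\gtrsim t$, after reducing $T$. For $t\ge\nu$, \eqref{low2} gives $|\p_y(u-\bar u)|\les\sqrt{t/\nu}$. Thus $|u-\bar u|\gtrsim t$ in a layer above the arc of thickness comparable to $\sqrt{\nu t}$, and the lower bound follows.
\end{proof}

\end{document}
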